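\documentclass[12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\MCG}{Map}
\DeclareMathOperator{\PMCG}{PMap}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\title{Rigidity and universality of big mapping class groups}
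\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish higher-rank rigidity for big mapping class groups. For an orientable infinite-type surface $\Sigma$ and a finite-index subgroup $\Gamma$ of $\SL_n(\Z)$, $n\geq 3$, we show that:
\begin{enumerate}
\item A homomorphism $\Gamma\to\MCG(\Sigma)$ that fixes a non-zero homology class has finite image. Unless $\Sigma$ is the Loch Ness monster, so does every homomorphism $\Gamma\to\PMCG(\Sigma)$.
\item If $\Sigma$ has countably many ends, then $\MCG(\Sigma)$ contains every countable group if and only if it contains $\SL_3(\Z)$, if and only if $\Sigma$ has infinite genus and $\MCG(\Sigma)$ has a dense conjugacy class.
\item The stabilizer of a clopen partition of the ends into two parts of infinite type carries a length function with integer translation lengths. Its bounded subgroups are exactly those that preserve a multicurve separating the two parts.
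\end{enumerate}
The proofs use the homology of $\Sigma$ with coefficients in Linnell's skew field.
\end{abstract}

\maketitle

Let $\Sigma$ be a surface\,\footnote{Surfaces are connected, orientable and without boundary.} of infinite type. We write $\MCG(\Sigma)$ for its group of orientation-preserving homeomorphisms up to isotopy, and $\PMCG(\Sigma)$ for the subgroup that fixes each end. Hern\'andez Hern\'andez, Hru\v{s}\'ak, Morales, Randecker, Sedano and Valdez~\cite{HHMRSV} sorted these groups by the dynamics of conjugation; see also the independent work of Lanier and Vlamis~\cite{LV}. They found that $\MCG(\Sigma)$ has a dense conjugacy class exactly when $\Sigma$ has a single maximal end and all its finite-type subsurfaces can be displaced. They also found that $\PMCG(\Sigma)$ has one exactly when $\Sigma$ is the Loch Ness monster, the surface with infinite genus and one end.

In this article we show that the same division governs a question about abstract groups: which countable groups occur as subgroups? In finite type, a theorem of Farb, Kaimanovich and Masur~\cite{FM,KM} says that homomorphisms from irreducible higher-rank lattices to mapping class groups have finite image. No such theorem holds for all big mapping class groups. Aougab, Patel and Vlamis~\cite{APV} proved that \emph{every} countable group embeds in $\MCG(\Sigma)$ if $\Sigma$ has infinite genus, no planar ends and a self-similar space of ends. For the other infinite-genus surfaces without planar ends, they showed that every finite group embeds and that hyperbolic isometry groups are virtually cyclic. Isometry groups are very special subgroups, however, and many others exist~\cite{AHLPS}. We know of no earlier example of a countable group that fails to embed in the mapping class group of even one of these surfaces. The two familiar obstructions, namely torsion and the circular order given by a fixed puncture~\cite{CC}, are both unavailable.

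Our first result says that one invariant homology class is enough to restore rigidity. \emph{Throughout the article, $\Gamma$ denotes a finite-index subgroup of $\SL_n(\Z)$ with $n\geq 3$.}

\begin{theorem}[Rigidity]\label{THM:Rigidity}
Let $\Sigma$ be an infinite-type surface and $\rho:\Gamma\to\MCG(\Sigma)$ a homomorphism. If $\rho(\Gamma)$ fixes a non-zero class in $H_1(\Sigma;\Z)$, then $\rho(\Gamma)$ is finite.
\end{theorem}

This applies to homomorphisms into the Torelli group of any infinite-type surface. For pure mapping class groups it gives a complete dichotomy.

\begin{corollary}\label{COR:Pure}
Let $\Sigma$ be an infinite-type surface. If $\Sigma$ is the Loch Ness monster, then $\PMCG(\Sigma)$ contains every countable group. Otherwise every homomorphism $\Gamma\to\PMCG(\Sigma)$ has finite image.
\end{corollary}

For the full mapping class group we settle the question of universality when the space of ends is countable.

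\begin{theorem}[Characterization of universality]\label{THM:Countable}
Let $\Sigma$ be an infinite-type surface with countably many ends. If $\MCG(\Sigma)$ has no dense conjugacy class, then every homomorphism $\Gamma\to\MCG(\Sigma)$ has finite image. Moreover, the following are equivalent:
\begin{enumerate}
\item $\MCG(\Sigma)$ contains every countable group.
\item $\MCG(\Sigma)$ contains $\SL_3(\Z)$.
\item $\Sigma$ has infinite genus and $\MCG(\Sigma)$ has a dense conjugacy class.
\end{enumerate}
\end{theorem}

For instance, the mapping class group of Jacob's ladder\,\footnote{The surface with exactly two ends, both non-planar.} contains all finite groups but no infinite quotient of $\Gamma$. Theorem~\ref{THM:Countable} also restricts actions of $\Gamma$ on closed surfaces, with no assumption of smoothness or of an invariant measure.

\begin{corollary}\label{COR:Dynamics}
Suppose that $\Gamma$ acts by homeomorphisms on a closed surface of positive genus. Then every countable closed invariant set is fixed pointwise by a finite-index subgroup. In particular, every infinite orbit has uncountable closure.
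\end{corollary}

All of these results come from a criterion for reducibility, which applies to arbitrary subgroups. A \emph{splitting} $\cS=(E_+,E_-)$ of $\Sigma$ is a partition of the set of ends that are not punctures into two non-empty clopen sets. Let $\MCG(\Sigma,\cS)$ be the subgroup preserving $E_+$ and $E_-$. A multicurve\,\footnote{Our multicurves have finitely many components.} is \emph{$\cS$-separating} if none of its complementary components has ends in both $E_+$ and $E_-$.

\begin{theorem}[Characterization of reducibility]\label{THM:Reduction}
Let $\cS$ be a splitting of an infinite-type surface $\Sigma$. There is a continuous length function $L:\MCG(\Sigma,\cS)\to\Z_{\geq 0}$ with the following properties.
\begin{enumerate}
\item A subgroup of $\MCG(\Sigma,\cS)$ preserves an $\cS$-separating multicurve if and only if $L$ is bounded on it.
\item For every $g\in\MCG(\Sigma,\cS)$, the limit $\|g\|=\lim_{k\to\infty}L(g^k)/k$ is an integer. It vanishes if and only if $g$ preserves an $\cS$-separating multicurve.
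\end{enumerate}
\end{theorem}

\begin{remark}
The integer $\|g\|$ is an invariant of conjugacy in $\MCG(\Sigma,\cS)$, and no tameness of $g$ is assumed. If $g$ preserves no $\cS$-separating multicurve, then it is undistorted in every finitely generated subgroup of $\MCG(\Sigma,\cS)$ containing it; compare~\cite{FLM} in finite type. It can have a $k$-th root in $\MCG(\Sigma,\cS)$ only if $k$ divides $\|g\|$.
\end{remark}

Theorem~\ref{THM:Reduction} also excludes some amenable groups. Lanier and Loving~\cite{LL} and Allcock~\cite{Al} used relatives of the first Grigorchuk group to disprove the Tits alternative for big mapping class groups. We show that the Grigorchuk group itself embeds in $\PMCG(\Sigma)$ only when $\Sigma$ is the Loch Ness monster; see Theorem~\ref{THM:Grigorchuk}.

\textbf{Technology}. The group ring of the free group $\pi_1(\Sigma)$ lies in a canonical skew field $\D$~\cite{Li}. A neighbourhood of $E_+$ determines a subspace of $H_1(\Sigma;\D)$, which a mapping class changes by only finitely many dimensions. The function $L$ counts them. Two features of $\D$ matter. Its dimensions are integers, so a minimization argument shows that distorted elements have invariant subspaces. It also remembers all of $\pi_1(\Sigma)$, so an invariant subspace comes with an invariant subsurface. Ordinary homology has the first feature but lacks the second.

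\textbf{Related ideas}. With untwisted coefficients, this dimension count is close to the flux homomorphisms of Aramayona, Patel and Vlamis~\cite{ArPV} and to the length functions of Grant, Rafi and Verberne~\cite{GRV}. Our use of $\D$ is inspired by the work of Friedl and L\"uck on the Thurston norm~\cite{FL}. Proposition~\ref{PROP:Fixed} is a form of a theorem of Schlichting~\cite{Sc} and Bergman--Lenstra~\cite{BL}, and we follow Wagner's proof~\cite{Wa}. Proposition~\ref{PROP:Homogeneous} parallels the power law for Willis' scale~\cite{Wil}. Bounded generation by distorted elements was used by Cornulier~\cite{Co} to obtain fixed points for commensurating actions on sets. The construction of embeddings in Theorem~\ref{THM:Countable} is that of~\cite{APV}.

\textbf{Structure of this article}. Section~\ref{SEC:Background} collects the results we quote, develops the fixed-point theory of valued lattices and attaches such a lattice to a splitting. Section~\ref{SEC:Reducible} proves Theorem~\ref{THM:Reduction} and works out an example. Theorem~\ref{THM:Rigidity} is proved in Section~\ref{SEC:Rigidity} and Theorem~\ref{THM:Countable} in Section~\ref{SEC:Countable}. Section~\ref{SEC:Misc} treats the Grigorchuk group and lists the cases that remain open.

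\section{Background}\label{SEC:Background}

\subsection{Infinite-type surfaces}
A surface is determined by its genus, its space of ends $E(\Sigma)$ and the closed subset of non-planar ends~\cite{Ri}. Homeomorphisms between sets of ends are always required to respect planarity. A \emph{puncture} is an isolated planar end. Subsurfaces are closed subsets with compact boundary, so a connected subsurface has infinite type exactly when one of its ends is not a puncture.

In the preorder of Mann and Rafi~\cite{MR}, $y\preccurlyeq x$ means that $x$ lies in the closure of the $\MCG(\Sigma)$-orbit of $y$. The maximal ends are therefore the points of the minimal closed invariant subsets of $E(\Sigma)$. It follows that every orbit closure contains a maximal end. If $E(\Sigma)$ is countable, then a minimal set has an isolated point, so every maximal end has a finite orbit. A subsurface is \emph{non-displaceable} if it meets each of its images under homeomorphisms of $\Sigma$.

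\begin{theorem}[\cite{HHMRSV}; see also \cite{LV}]\label{THM:Dense}
For an infinite-type surface $\Sigma$, the existence of a dense conjugacy class in $\MCG(\Sigma)$ is equivalent to the following: there is exactly one maximal end, and no finite-type subsurface is non-displaceable.
\end{theorem}

\subsection{Stabilizers of curves}\label{SSEC:Circle}
Let $\Sigma$ be a surface whose fundamental group $\pi$ is free and non-abelian. Choose a complete hyperbolic metric for which the limit set of $\pi$ is the whole circle at infinity. Lifts of homeomorphisms of $\Sigma$ extend to this circle, and homotopic homeomorphisms are isotopic~\cite{CaCo,Ep}. The boundary maps of all orientation-preserving lifts thus form a group $\widetilde M\leq\Homeo^+(S^1)$ with an exact sequence
\[
1\to\pi\to\widetilde M\to\MCG(\Sigma)\to 1.
\]
Conjugation embeds $\widetilde M$ in $\Aut(\pi)$. The next lemma is well known.

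\begin{lemma}\label{LEM:Stab}
Let $c$ be a non-trivial free homotopy class of oriented closed curves in $\Sigma$, possibly non-simple or peripheral. There is a homomorphism $\Stab(c)\to\Homeo^+(S^1)$ whose kernel embeds in $\Homeo^+(\R)$.
\end{lemma}

\begin{proof}
Let $a\in\pi$ represent $c$, and let $\langle a_0\rangle$ be the maximal cyclic subgroup containing it. The centralizer of $a$ in $\widetilde M$ maps onto $\Stab(c)$ with kernel $\langle a_0\rangle$. It fixes each fixed point of $a$ on the circle, so it preserves any component $I$ of their complement. Hence $\Stab(c)$ acts on the circle $I/\langle a_0\rangle$. An element of the kernel has a unique lift that fixes $I$ pointwise. These lifts embed the kernel in the stabilizer of a point in $\Homeo^+(S^1)$.
\end{proof}

\subsection{The groups $\SL_n(\Z)$}
We quote two theorems. Write $e_{ij}$ for the elementary matrices.

\begin{theorem}[Carter--Keller~\cite{CK}]\label{THM:CK}
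For each $n\geq 3$ there is an $N$ such that every element of $\SL_n(\Z)$ is a product of $N$ powers of the matrices $e_{ij}$.
\end{theorem}

\begin{theorem}[Witte~\cite{Wit}]\label{THM:Witte}
Every homomorphism from $\Gamma$ to $\Homeo^+(S^1)$ has finite image. Consequently every homomorphism from $\Gamma$ to $\Homeo^+(\R)$ is trivial.
\end{theorem}

Applying this to finite-index subgroups of $\Gamma$ and using Lemma~\ref{LEM:Stab}, we obtain:

\begin{corollary}\label{COR:Curve}
Let $\Sigma$ be as in Section~\ref{SSEC:Circle} and let $\rho:\Gamma\to\MCG(\Sigma)$ be a homomorphism. If the homotopy class of some non-contractible closed curve has a finite $\rho(\Gamma)$-orbit, then $\rho(\Gamma)$ is finite.
\end{corollary}

\subsection{Linnell's skew field}
For a countable group $G$, let $\D(G)$ be the division closure of $\C G$ in the algebra of operators affiliated with the group von Neumann algebra. The construction is natural, so the action of $\Aut(G)$ on $\C G$ extends to $\D(G)$. Beyond this, we need only the following facts.

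\begin{theorem}[Linnell~\cite{Li}; see also {\cite[Chapter 10]{Lu}}]\label{THM:Linnell}
Let $\pi$ be a countable free group.
\begin{enumerate}
\item $\D(\pi)$ is a skew field containing $\C\pi$.
\item Suppose that $\pi$ is a normal subgroup of finite index in $G$, and that $G$ has no non-trivial finite normal subgroup. Then $\D(G)$ is the crossed product $\D(\pi)*(G/\pi)$. It is a ring of $l\times l$ matrices over a skew field, where $l$ is the least common multiple of the orders of the finite subgroups of $G$.
\end{enumerate}
\end{theorem}

Part (2) is used only in Section~\ref{SEC:Misc}.

\subsection{Valued lattices}

\begin{definition}
A \emph{valued lattice} is a lattice $(\cL,\wedge,\vee)$ with a strictly increasing function $r:\cL\to\Z$ such that
\[
r(X\vee Y)+r(X\wedge Y)=r(X)+r(Y).
\]
An \emph{automorphism} is a lattice automorphism that preserves the differences $r(X)-r(Y)$.
\end{definition}

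The formula
\[
d(X,Y)=r(X\vee Y)-r(X\wedge Y)=2r(X\vee Y)-r(X)-r(Y)
\]
defines a metric on $\cL$~\cite[Chapter X]{Bi}. Automorphisms are isometries, and $|r(X)-r(Y)|\leq d(X,Y)$.

\begin{lemma}[Uncrossing]\label{LEM:Uncross}
For all $X,X',Y,Y'\in\cL$,
\[
d(X\vee X',Y\vee Y')+d(X\wedge X',Y\wedge Y')\leq d(X,Y)+d(X',Y').
\]
\end{lemma}

\begin{proof}
Put $Z=X\vee Y$ and $Z'=X'\vee Y'$. Since $(X\wedge X')\vee(Y\wedge Y')\leq Z\wedge Z'$, the left side is at most
\[
2r(Z\vee Z')+2r(Z\wedge Z')-r(X)-r(X')-r(Y)-r(Y').
\]
The first two terms add up to $2r(Z)+2r(Z')$, so this is the right side.
\end{proof}

For an automorphism $g$, set $\|g\|=\min_{X\in\cL}d(X,gX)$. This is a non-negative integer, and it vanishes exactly when $g$ has a fixed point.

\begin{proposition}\label{PROP:Homogeneous}
For every $X\in\cL$ and $k\geq 1$ we have $d(X,g^kX)\geq k\|g\|$. Moreover, $d(X,g^kX)/k$ converges to $\|g\|$.
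\end{proposition}

\begin{proof}
For a tuple $(X_i)$ of elements of $\cL$ indexed by $\Z/k\Z$, put
\[
\Phi\big((X_i)\big)=\sum_{i\in\Z/k\Z}d(X_i,gX_{i+1}).
\]
The values of $\Phi$ are non-negative integers, so it has a minimum $m$. By Lemma~\ref{LEM:Uncross}, the values of $\Phi$ at the coordinatewise join and meet of two minimizers add up to at most $2m$. Hence the join is again a minimizer. Cyclic shifts of minimizers are minimizers too. The join of all shifts of one minimizer is a constant tuple, and so $m\geq k\|g\|$.

Now take $X_i=g^{-i}X$ for $0\leq i<k$. All terms of $\Phi$ vanish except the last, which is $d(X,g^kX)$. This proves the inequality. If $Y$ realizes $\|g\|$, then $d(X,g^kX)\leq k\|g\|+2d(X,Y)$, which gives the limit.
\end{proof}

\begin{proposition}\label{PROP:Fixed}
A group of automorphisms of a valued lattice with a bounded orbit has a fixed point.
\end{proposition}

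\begin{proof}
Let $\cO$ be a bounded orbit and $\mathcal F$ the set of meets of finite non-empty subsets of $\cO$. For $X\in\mathcal F$ and $U\in\cO$, put $e(X,U)=r(X\vee U)-r(U)$. This is non-decreasing in $X$, and it lies between $0$ and the diameter of $\cO$. Let
\[
m=\min_{X\in\mathcal F}\ \max_{U\in\cO}\ e(X,U),
\]
and let $\mathcal F_0$ be the set of those $X$ that attain the minimum. By monotonicity, $\mathcal F_0$ is closed under meets. For $X\in\mathcal F_0$, define
\[
\cO(X)=\{U\in\cO: e(X,U)=m\},\qquad N(X)=\bigwedge_{U\in\cO(X)}(X\vee U).
\]
This meet exists: its finite submeets lie above $X$, and one with the least value of $r$ lies below all the others.

Suppose that $X'\leq X$ in $\mathcal F_0$ and $U\in\cO(X')$. Then $m=e(X',U)\leq e(X,U)\leq m$. Hence $U\in\cO(X)$ and $X'\vee U=X\vee U$. It follows that $N(X)\leq N(X')$, so the family $\{N(X):X\in\mathcal F_0\}$ is directed upwards. On this family $r$ is bounded above by $m+\sup_{\cO}r<\infty$. The family therefore has a greatest element. Since the family is invariant, that element is fixed.
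\end{proof}

\begin{corollary}\label{COR:Fixed}
Every action of $\Gamma$ on a valued lattice has a fixed point.
\end{corollary}

\begin{proof}
By Proposition~\ref{PROP:Fixed} it is enough to show that orbits are bounded. We may therefore pass to a finite-index subgroup and assume that $\Gamma$ is normal in $\SL_n(\Z)$, of index $q$ say. Fix a point $X$ of the lattice.

Let $u$ be a conjugate of some $e_{ij}^q$, so that $u\in\Gamma$. The identity $e_{ij}^{k^2}=[e_{il}^k,e_{lj}^k]$ shows that $u^{k^2}$ has word length $O(k)$ in $\SL_n(\Z)$, and hence in $\Gamma$. By Proposition~\ref{PROP:Homogeneous},
\[
k^2\|u\|\leq d(X,u^{k^2}X)=O(k).
\]
Thus $u$ has a fixed point, and $d(X,u^bX)$ is bounded independently of $b\in\Z$.

Write $\gamma\in\Gamma$ as in Theorem~\ref{THM:CK}. Divide each exponent by $q$ and move the factors given by the remainders to the right. We obtain $\gamma=u_1^{b_1}\cdots u_N^{b_N}w$, where the $u_i$ belong to a fixed finite set of conjugates as above and $w$ belongs to a fixed finite subset of $\Gamma$. The triangle inequality now bounds $d(X,\gamma X)$ uniformly.
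\end{proof}

\subsection{The valued lattice of a splitting}\label{SSEC:Lattice}
Let $\Sigma$ be an infinite-type surface with universal cover $p:\widetilde\Sigma\to\Sigma$ and deck group $\pi$, and put $\D=\D(\pi)$. For $X\subset\Sigma$, let $H_*(X;\D)$ be the homology of the complex of left $\D$-vector spaces $\D\otimes_{\Z\pi}C_*(p^{-1}(X))$. We write
\[
V=H_1(\Sigma;\D),\qquad V(X)=\operatorname{im}\big(H_1(X;\D)\to V\big).
\]
If $1\neq a\in\pi$, then $a-1$ is invertible in $\D$. A non-contractible circle therefore has no homology with these coefficients. By Mayer--Vietoris, cutting $\Sigma$ into subsurfaces along finitely many essential curves decomposes $V$ as the direct sum of their first homology groups. A piece $X$ of finite type contributes dimension $-\chi(X)$.

Let $\tilde f$ be a lift of a homeomorphism $f$, inducing $\varphi\in\Aut(\pi)$. The map $\delta\otimes c\mapsto\varphi(\delta)\otimes\tilde f(c)$ gives a $\varphi$-semilinear bijection of $V$ that sends $V(X)$ to $V(f(X))$. It is unchanged by isotopy, so the group $\widetilde M$ of Section~\ref{SSEC:Circle} acts on $V$. A deck transformation $a$ acts by
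\[
\delta\otimes c\ \longmapsto\ a\delta a^{-1}\otimes ac=a\delta\otimes c,
\]
that is, as the scalar $a$, and so it preserves every subspace. Hence $\MCG(\Sigma)$ acts on the set of subspaces of $V$. This action preserves sums, intersections and dimensions of quotients.

Now let $\cS=(E_+,E_-)$ be a splitting. Choose an exhaustion $K_1\subset K_2\subset\cdots$ of $\Sigma$ by connected finite-type subsurfaces of negative Euler characteristic whose complementary components all have infinite type. Every finite-type subsurface lies in some $K_j$. We take $K_1$ so large that no complementary component has ends in both $E_+$ and $E_-$. Let $A_j$ be the closure of the union of those components of $\Sigma\setminus K_j$ that have ends in $E_+$, and put $W_j=A_j\cup K_j$. The $A_j$ decrease and the $W_j$ increase.

\begin{definition}
The lattice $\cL(\cS)$ consists of the subspaces $U\subset V$ such that $V(A_j)\subset U\subset V(W_j)$ for some $j$. For such $U$ and $j$ we put
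\[
r(U)=\dim U/V(A_j)-\dim V(A_1)/V(A_j).
\]
\end{definition}

Since $\dim V(W_j)/V(A_j)=-\chi(K_j)$, the number $r(U)$ is finite, and it does not depend on $j$. With sum and intersection, $\cL(\cS)$ is a valued lattice, and
\[
d(U,U')=\dim\,(U+U')/(U\cap U').
\]
Suppose that $f$ preserves $\cS$ and that $f(K_j)$ lies in the interior of $K_i$. Then $A_i\subset f(A_j)$ and $f(W_j)\subset W_i$. Thus $\MCG(\Sigma,\cS)$ acts on $\cL(\cS)$ by automorphisms.

\section{Reducible subgroups}\label{SEC:Reducible}

In this section we identify the groups that have a fixed point in $\cL(\cS)$.

\begin{theorem}\label{THM:FixedReducible}
A subgroup $\Lambda\leq\MCG(\Sigma,\cS)$ fixes a point of $\cL(\cS)$ if and only if it preserves an $\cS$-separating multicurve.
\end{theorem}

\subsection{From subspaces to subsurfaces}
The following lemma is the reason for our choice of coefficients.

\begin{lemma}\label{LEM:Detect}
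Let $X$ and $W$ be connected subsurfaces of $\Sigma$, and suppose that no component of $\Sigma\setminus W$ is relatively compact. If $V(X)\subset V(W)$ and $X\cap W$ contains a loop that is not contractible in $\Sigma$, then every loop in $X$ is homotopic into $W$.
\end{lemma}

\begin{proof}
Take a base point $x$ on the given loop, and let $a\in\pi$ be the class of that loop.

First, $\pi_1(W)$ is a free factor of $\pi$. Indeed, we can exhaust $\Sigma$ by starting from $W$ and successively attaching compact connected surfaces along some, but not all, of their boundary circles. Up to homotopy, each step attaches finitely many arcs. So there is a free basis $\mathcal B$ of $\pi$ that contains a free basis $\mathcal B_W$ of $\pi_1(W)$.

Fix a lift $\tilde x$ of $x$. For $h\in\pi$, let $[h]\in H_1(\Sigma,x;\D)$ be the class of a path from $\tilde x$ to $h\tilde x$. The classes $[y]$ with $y\in\mathcal B$ form a basis of $H_1(\Sigma,x;\D)$, and $V$ is the kernel of the boundary map, which sends $[h]$ to $h-1$. Let $P$ be the span of the classes $[y]$ with $y\in\mathcal B_W$. It contains $V(W)$ and $[a]$.

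Let $h\neq 1$ be represented by a loop in $X$. Then
\[
(h-1)^{-1}[h]-(a-1)^{-1}[a]
\]
is represented by a cycle in $X$. It therefore lies in $V(X)\subset V(W)\subset P$, and we conclude that $[h]\in P$.

The coefficient of $[y]$ in $[h]$ is the Fox derivative $\partial h/\partial y\in\Z\pi$. It is a signed sum of \emph{distinct} elements of $\pi$, one for each edge labelled $y$ on the geodesic from $1$ to $h$ in the Cayley tree. Since $\Z\pi$ embeds in $\D$, it vanishes only if $y$ does not occur in the reduced word for $h$. Hence $h\in\pi_1(W)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{THM:FixedReducible} and~\ref{THM:Reduction}}

\begin{proof}[Proof of Theorem~\ref{THM:FixedReducible}]
Suppose that $\Lambda$ preserves an $\cS$-separating multicurve. Let $Y$ be the closure of the union of the complementary components that have ends in $E_+$. Then $A_j\subset Y\subset W_j$ for large $j$, so $V(Y)$ is a point of $\cL(\cS)$ fixed by $\Lambda$.

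Conversely, suppose that $\Lambda$ fixes $U$, where $V(A_j)\subset U\subset V(W_j)$. Let $f$ represent an element of $\Lambda$ and let $C$ be a component of $A_j$. Then
\[
V(f(C))\subset f(U)=U\subset V(W_j).
\]
Both $f(C)$ and $W_j$ are neighbourhoods of some end in $E_+$, so they share a non-contractible loop. By Lemma~\ref{LEM:Detect}, every loop in $f(C)$ is homotopic into $W_j$.

Let $\cX$ be the set of all $\Lambda$-translates of isotopy classes of essential simple closed curves contained in $A_j$, including the boundary curves. We have shown that every curve of $\cX$ can be isotoped into $W_j$. It remains to extract a multicurve from $\cX$.

Represent all curves and $\partial K_j$ by geodesics. For a finite set $\mathcal Y\subset\cX$, take a regular neighbourhood of the union of $A_j$ and the curves in $\mathcal Y$, and add its complementary discs and once-punctured discs. This gives a subsurface $Y(\mathcal Y)$ with essential boundary, which lies between $A_j$ and $W_j$ up to isotopy. Since $K_j$ has finite type, increasing sequences of such subsurfaces stabilize up to isotopy. Hence there is a $\mathcal Y$ for which every curve of $\cX$ can be isotoped into $Y=Y(\mathcal Y)$.

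Let $\cX^\perp$ be the set of essential simple closed curves having zero intersection number with every member of $\cX$. Any curve that can be isotoped off $Y$ belongs to $\cX^\perp$. Conversely, a curve in $\cX^\perp$ crosses neither $\partial A_j$ nor $\mathcal Y$. It is not a non-boundary curve of $A_j$, because such a curve crosses another curve in $A_j$. So it can be isotoped off $Y$. It follows that the curves of $\partial Y$ are exactly the members of $\cX^\perp$ that have zero intersection number with all of $\cX^\perp$. This description is $\Lambda$-invariant. Finally, the multicurve defined by $\partial Y$ is $\cS$-separating, since $Y$ lies between $A_j$ and $W_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:Reduction}]
Define
\[
L(g)=d\big(V(A_1),\,gV(A_1)\big).
\]
This is a length function. It vanishes on the open subgroup of $\MCG(\Sigma,\cS)$ that fixes each curve of $\partial K_1$, so it is continuous. Part (1) follows from Proposition~\ref{PROP:Fixed} and Theorem~\ref{THM:FixedReducible}. By Proposition~\ref{PROP:Homogeneous}, the limit in (2) is the integer $\min_U d(U,gU)$. Part (2) then follows from Theorem~\ref{THM:FixedReducible} applied to $\langle g\rangle$.
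\end{proof}

\subsection{An illustrative example}
Let $S$ be a closed surface of genus two and $\Sigma\to S$ the infinite cyclic cover dual to a non-separating curve. Then $\Sigma$ is Jacob's ladder, and its two ends form a splitting. A generator $h$ of the deck group adds a torus with two boundary components to one half of $\Sigma$. It changes $r$ by $\pm2$ and moves the subspace of that half by distance $2$. Therefore $\|h\|=2$.

To see what the coefficients contribute, let $\alpha\subset S$ bound a one-holed torus that lifts to $\Sigma$. Let $\beta$ be the image of $\alpha$ under a high power of a pseudo-Anosov element of the Torelli group of $S$. Then $\beta$ also bounds a torus that lifts, and $\alpha$ and $\beta$ fill $S$. By Thurston's construction~\cite{FMa}, the product of Dehn twists $\tau_\alpha\tau_\beta^{-1}$ is pseudo-Anosov. It has a lift $g$ which is a product of two infinite multitwists about null-homologous curves. Thus $g$ acts trivially on $H_1(\Sigma;\Z)$, and no length function built from that action can detect it. On the other hand, $g$ has no periodic closed curve, so $\|g\|\geq 1$ by Theorem~\ref{THM:Reduction}.

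\section{Homomorphisms from $\SL_n(\Z)$}\label{SEC:Rigidity}

In this section $\Sigma$ is any infinite-type surface and $\rho:\Gamma\to\MCG(\Sigma)$ is a homomorphism.

\subsection{Useful lemmas}

\begin{lemma}\label{LEM:Clopen}
If $\rho(\Gamma)$ preserves a clopen set $C$ with $\emptyset\neq C\neq E(\Sigma)$, then $\rho(\Gamma)$ is finite.
\end{lemma}

\begin{proof}
If $C$ or its complement consists of punctures, then that set is finite by compactness, and a loop around one of these punctures has a finite orbit. Otherwise $C$ determines a splitting $\cS$ preserved by $\rho(\Gamma)$. By Corollary~\ref{COR:Fixed}, there is a fixed point in $\cL(\cS)$. By Theorem~\ref{THM:FixedReducible}, there is an invariant multicurve. In both cases Corollary~\ref{COR:Curve} applies.
\end{proof}

\begin{lemma}\label{LEM:Cover}
Let $\widehat\Sigma\to\Sigma$ be a covering by an infinite-type surface and let $\Gamma_0\leq\Gamma$ have finite index. Suppose that $\hat\rho:\Gamma_0\to\MCG(\widehat\Sigma)$ is a homomorphism such that each $\hat\rho(\gamma)$ is represented by a lift of a representative of $\rho(\gamma)$. If $\hat\rho$ has finite image, then so does $\rho$.
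\end{lemma}

\begin{proof}
The kernel of $\hat\rho$ fixes the homotopy class of a non-contractible closed curve in $\widehat\Sigma$, and hence that of its projection. Apply Corollary~\ref{COR:Curve}.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:Rigidity}}
By Poincar\'e duality, $\rho(\Gamma)$ fixes a non-zero class in $H^1_c(\Sigma;\Z)$. Represent it by a compactly supported map $u:\Sigma\to\R/\Z$, and let $q\Z$, $q\geq 0$, be the image of $u_*:\pi\to\Z$. Let $\widehat\Sigma$ be the cover corresponding to $\ker u_*$, which has infinite type, and let $\hat u:\widehat\Sigma\to\R$ be a lift of $u$. The function $\hat u$ is proper on the preimage of each compact subset of $\Sigma$. Hence the set
\[
A=\{\hat u\geq 1/2\}
\]
has compact frontier, and it determines a clopen set $C\subset E(\widehat\Sigma)$.

We can arrange that $\emptyset\neq C\neq E(\widehat\Sigma)$. If $q\neq 0$, this holds because $\hat u$ is unbounded in both directions. If $q=0$, then $\widehat\Sigma=\Sigma$ and $\hat u$ defines an integer-valued function on the ends. That function is not constant, since the class of $u$ is non-zero. It then suffices to add a suitable integer to $\hat u$.

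Let $f$ represent an element of $\rho(\Gamma)$. Since $f$ fixes the class of $u$, the map $u\circ f-u$ lifts to a compactly supported function $w_f:\Sigma\to\R$. Moreover $f$ lifts to $\widehat\Sigma$, and each lift $\hat f$ satisfies
\[
\hat u\circ\hat f=\hat u+w_f+k(\hat f)\qquad\text{for some } k(\hat f)\in\Z,
\]
where $w_f$ is pulled back to $\widehat\Sigma$. The integer $k(\hat f)$ is additive under composition and constant along lifted isotopies. On the deck group it defines an isomorphism onto $q\Z$. So it induces a homomorphism $\Gamma\to\Z/q\Z$. The kernel $\Gamma_0$ has finite index; for $q=0$ this follows from Theorem~\ref{THM:Witte}. Choosing the lifts with $k(\hat f)=0$ gives a homomorphism $\hat\rho:\Gamma_0\to\MCG(\widehat\Sigma)$.

For such a lift, the symmetric difference $A\,\triangle\,\hat f^{-1}(A)$ lies over the support of $w_f$, and $\hat u$ is bounded on it. It is therefore relatively compact. Hence $\hat\rho(\Gamma_0)$ preserves $C$, and Lemmas~\ref{LEM:Clopen} and~\ref{LEM:Cover} finish the proof. \qed

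\begin{proof}[Proof of Corollary~\ref{COR:Pure}]
For the Loch Ness monster, $\PMCG(\Sigma)=\MCG(\Sigma)$ contains every countable group by~\cite{APV}. Any other infinite-type surface has at least two ends, so Lemma~\ref{LEM:Clopen} applies.
\end{proof}

\section{Surfaces with countably many ends}\label{SEC:Countable}

The group $\MCG(\Sigma)$ may fix two ends without preserving any clopen set that separates them. When $E(\Sigma)$ is countable, we show that this cannot happen for $\Gamma$. We then turn to surfaces with one maximal end.

\subsection{Two fixed ends}

\begin{proposition}\label{PROP:TwoEnds}
Let $\Sigma$ be an infinite-type surface with countably many ends. If the image of $\rho:\Gamma\to\MCG(\Sigma)$ fixes two distinct ends $x_0$ and $x_1$, then it is finite.
\end{proposition}

\begin{proof}
Call a clopen set $C\subset E(\Sigma)$ \emph{admissible} if it contains $x_0$ but not $x_1$. By Lemma~\ref{LEM:Clopen}, it is enough to find an invariant admissible set. Suppose there is none.

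Every end has a Cantor--Bendixson rank. On a non-empty compact set of ends the rank attains a maximum, and it does so at finitely many points. Fix a finite generating set of $\Gamma$. For admissible $C$, let $\eta(C)$ be the largest rank of a point in one of the sets $C\triangle sC$, where $s$ is a generator. Choose $C$ for which the ordinal $\eta=\eta(C)$ is least.

The set of points of $C$ of rank greater than $\eta$ is invariant. So for each $\gamma\in\Gamma$, the compact set $C\triangle\gamma C$ has no point of rank greater than $\eta$, and only finitely many of rank $\eta$. Let $E_\eta$ be the set of ends of rank $\eta$. Consider the subsets of $E_\eta$ that differ from $C\cap E_\eta$ by a finite set avoiding $x_0$ and $x_1$. With union, intersection and relative cardinality, they form a valued lattice on which $\Gamma$ acts. By Corollary~\ref{COR:Fixed}, one of them is invariant; call it $T$.

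For each of the finitely many points $y\in T\triangle(C\cap E_\eta)$, choose a clopen neighbourhood in which $y$ is the only point of rank at least $\eta$. Take these neighbourhoods pairwise disjoint and disjoint from $\{x_0,x_1\}$. Let $C'$ be the symmetric difference of $C$ with their union. Then $C'$ is admissible, and its set of points of rank at least $\eta$ is invariant. Hence $\eta(C')<\eta$, a contradiction.
\end{proof}

\subsection{One maximal end}

\begin{lemma}\label{LEM:OneEnd}
Let $\Sigma$ be an infinite-type surface with countably many ends and a unique maximal end $x$.
\begin{enumerate}
\item If the genus is zero or infinite, then $\MCG(\Sigma)$ has a dense conjugacy class.
\item If the genus is infinite, then $\MCG(\Sigma)$ contains every countable group.
\item If the genus is finite and positive, then every homomorphism $\rho:\Gamma\to\MCG(\Sigma)$ has finite image.
\end{enumerate}
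\end{lemma}

\begin{proof}
Put $Y=E(\Sigma)\setminus\{x\}$. We first show that $Y\cong Y\times\N$.

We claim that every compact open set $C\subset Y$ has a clopen copy in $N\setminus\{x\}$, for each neighbourhood $N$ of $x$. We use induction on the largest rank in $C$ and on the number of points of that rank. Let $y\in C$ have the largest rank. The end $x$ is fixed by $\MCG(\Sigma)$ and lies in the orbit closure of $y$. So some clopen neighbourhood $C_1\subset C$ of $y$ has a copy in $N\setminus\{x\}$. By induction, $C\setminus C_1$ has a copy in a smaller neighbourhood of $x$ that misses the first copy. This proves the claim.

Write $Y$ as a disjoint union of compact open sets $C_i$. By the claim, we can choose infinitely many copies of each $C_i$, all pairwise disjoint and converging to $x$. Their union is a clopen subset of $Y$ homeomorphic to $Y\times\N$. Such a subset absorbs a further disjoint copy of $Y\times\N$. Hence $Y\cong Y\sqcup(Y\times\N)\cong Y\times\N$.

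\emph{Infinite genus}. The end $x$ is non-planar, because it lies in the orbit closure of a non-planar end. Let $\Lambda$ be a countably infinite group. Following~\cite{APV}, remove from $\Sigma$ the interiors of disjoint closed discs $D_\lambda^{\pm}$, for $\lambda\in\Lambda\setminus\{1\}$, which converge to $x$. Take one copy of the result for each $\mu\in\Lambda$. Glue $\partial D_\lambda^+$ in copy $\mu$ to $\partial D_\lambda^-$ in copy $\mu\lambda$, by an orientation-reversing map that depends only on $\lambda$.

In the resulting surface, all copies of $x$ merge into one non-planar end, and the space of ends is the one-point compactification of $Y\times\Lambda$. The surface is therefore homeomorphic to $\Sigma$. The group $\Lambda$ acts by left translation and permutes the copies freely. Since each copy has positive genus, the action on homology is faithful. This proves (2), as every countable group lies in a countably infinite one. A finite-type subsurface meets only finitely many copies, so some element of $\Lambda$ displaces it. Theorem~\ref{THM:Dense} gives (1) in this case.

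\emph{Genus zero}. Embed $Y$ as a closed subset of $\R$. Then $\Sigma\cong\R^2\setminus(\Z\times Y)$, and horizontal integer translations displace every finite-type subsurface. Again Theorem~\ref{THM:Dense} gives (1).

\emph{Finite positive genus}. Write $\Sigma=S\setminus E$, where $S$ is a closed surface and $E$ is identified with $E(\Sigma)$. Filling in all ends except $x$ gives a homomorphism $\MCG(\Sigma)\to\MCG(S\setminus\{x\})$. The target fixes the loop around $x$. By Corollary~\ref{COR:Curve}, a finite-index subgroup $\Gamma_0\leq\Gamma$ maps trivially to it, and so acts trivially on $H_1(S;\Z)$.

Let $\widehat S\to S$ be a connected infinite cyclic cover and let $\widehat\Sigma$ be the preimage of $\Sigma$. The ends of $\widehat\Sigma$ are the points over $E$ together with the two ends of $\widehat S$, so there are countably many. Taking the lifts that fix a chosen point over $x$ defines a homomorphism $\hat\rho:\Gamma_0\to\MCG(\widehat\Sigma)$. These lifts commute with the deck group, and so they fix both ends of $\widehat S$. Proposition~\ref{PROP:TwoEnds} and Lemma~\ref{LEM:Cover} give (3).
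\end{proof}

\subsection{Proof of Theorem~\ref{THM:Countable}}
Suppose that $\MCG(\Sigma)$ has no dense conjugacy class, and let $\rho:\Gamma\to\MCG(\Sigma)$ be a homomorphism. If there are at least two maximal ends, then a finite-index subgroup of $\Gamma$ fixes two of them, because their orbits are finite. Then $\rho(\Gamma)$ is finite by Proposition~\ref{PROP:TwoEnds}. If there is only one, then the genus is finite and positive by Lemma~\ref{LEM:OneEnd}(1), and Lemma~\ref{LEM:OneEnd}(3) applies. This proves the first assertion.

$\mathbf{(3)\Rightarrow(1)}$ follows from Theorem~\ref{THM:Dense} and Lemma~\ref{LEM:OneEnd}(2), and $\mathbf{(1)\Rightarrow(2)}$ is immediate.

$\mathbf{(2)\Rightarrow(3)}$. By the first assertion, $\MCG(\Sigma)$ has a dense conjugacy class, so there is a unique maximal end $x$. Suppose that the genus is finite. Every finite subgroup of $\MCG(\Sigma)$ is realized by a group of homeomorphisms~\cite{ACCL}. That group acts on the closed surface $\Sigma\cup E(\Sigma)$, preserving orientation and fixing $x$, and hence is cyclic. But $\SL_3(\Z)$ contains $(\Z/2\Z)^2$. So the genus is infinite. \qed

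\begin{proof}[Proof of Corollary~\ref{COR:Dynamics}]
Let $S$ be the surface and $E$ the invariant set. We may assume that $E$ is infinite and that the action preserves orientation. Then $\Sigma=S\setminus E$ has infinite type and its space of ends is $E$. A compact subsurface carrying all the genus is non-displaceable. By Theorems~\ref{THM:Dense} and~\ref{THM:Countable}, the image of $\Gamma$ in $\MCG(\Sigma)$ is finite. The kernel fixes $E$ pointwise.
\end{proof}

\section{Miscellaneous results and open questions}\label{SEC:Misc}

We first use the uncrossing lemma to obtain a second obstruction, which involves no distortion. We then record what our arguments do not decide.

\subsection{Finite centralizers and the Grigorchuk group}

\begin{lemma}\label{LEM:Divisible}
Let $F\cong(\Z/2\Z)^k$ be a subgroup of $\MCG(\Sigma)$, and let $U\subsetneq U'$ be $F$-invariant subspaces of $V$. Then $\dim U'/U\geq 2^{k-1}$.
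\end{lemma}

\begin{proof}
Let $G$ be the preimage of $F$ in $\widetilde M$. It acts semilinearly on $U'/U$, with $\pi$ acting by scalars. Thus $U'/U$ is a non-zero module over the crossed product $\D*F$.

A finite subgroup of $G$ is cyclic, because it lies in $\Homeo^+(S^1)$. It also injects into $F$, so its order is at most two. A finite normal subgroup of $G$ centralizes $\pi$ and is therefore trivial. By Theorem~\ref{THM:Linnell}(2), $\D*F$ is a ring of $l\times l$ matrices over a skew field, with $l\leq 2$. It has dimension $2^k$ over $\D$ and is the sum of $l$ copies of its unique simple module. Every non-zero module therefore has dimension at least $2^k/l$.
\end{proof}

\begin{proposition}\label{PROP:Centralizer}
Let $\Lambda\leq\MCG(\Sigma,\cS)$ be finitely generated. If its centralizer in $\MCG(\Sigma,\cS)$ contains $(\Z/2\Z)^k$ for every $k$, then $\Lambda$ preserves an $\cS$-separating multicurve.
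\end{proposition}

\begin{proof}
Let $m$ be the minimum on $\cL(\cS)$ of the function $U\mapsto\sum_s d(U,sU)$, where $s$ runs over a finite generating set. Choose $F\cong(\Z/2\Z)^k$ in the centralizer with $2^{k-1}>m$. The set of minimizers is $F$-invariant, and it is closed under sums by Lemma~\ref{LEM:Uncross}. So there is an $F$-invariant minimizer $U$. For each generator $s$, the spaces $U\cap sU\subset U+sU$ are $F$-invariant and their quotient has dimension at most $m$. By Lemma~\ref{LEM:Divisible} they are equal. Hence $\Lambda$ fixes $U$, and Theorem~\ref{THM:FixedReducible} applies.
\end{proof}

\begin{theorem}\label{THM:Grigorchuk}
Let $\Sigma$ be an infinite-type surface other than the Loch Ness monster. Then the first Grigorchuk group does not embed in $\PMCG(\Sigma)$.
\end{theorem}

\begin{proof}
The Grigorchuk group contains an infinite finitely generated $2$-group $K$ such that $K\times K$ embeds in $K$~\cite[Chapter VIII]{dlH}. In particular, $K$ contains $(\Z/2\Z)^k$ for every $k$. Suppose that $K\times K\leq\PMCG(\Sigma)$, and put $\Lambda=K\times 1$.

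If $\Sigma$ has a puncture, then $\Lambda$ fixes the loop around it. Otherwise $\Sigma$ has a splitting, and $\Lambda$ preserves a multicurve by Proposition~\ref{PROP:Centralizer}. In both cases a finite-index subgroup $\Lambda_0\leq\Lambda$ fixes a non-trivial homotopy class of oriented closed curves. Since $\Homeo^+(\R)$ is torsion-free, Lemma~\ref{LEM:Stab} embeds $\Lambda_0$ in $\Homeo^+(S^1)$. A torsion subgroup of $\Homeo^+(S^1)$ acts freely, so it is abelian by H\"older's theorem. Being finitely generated, $\Lambda_0$ is then finite, a contradiction.
\end{proof}

\subsection{Questions}
Our proof of Corollary~\ref{COR:Fixed} depends on bounded generation by unipotent elements, so it says nothing about cocompact lattices.

\begin{question}
Does Theorem~\ref{THM:Rigidity} hold for every lattice in a simple Lie group with finite centre and real rank at least two?
\end{question}

When there are uncountably many ends, Lemma~\ref{LEM:Clopen} gives rigidity for the full mapping class group provided some non-empty proper clopen set of ends has a finite orbit. The general case remains open.

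\begin{question}
If $\MCG(\Sigma)$ contains every countable group, must the space of ends of $\Sigma$ be self-similar?
\end{question}

For planar surfaces with one maximal end, we excluded $\SL_3(\Z)$ only through its torsion.

\begin{question}
Does some finite-index subgroup of $\SL_3(\Z)$ embed in $\MCG(\R^2\setminus\Z^2)$?
\end{question}

Finally, Theorem~\ref{THM:Grigorchuk} suggests a Burnside problem.

\begin{question}
Is every finitely generated torsion subgroup of the mapping class group of Jacob's ladder finite?
\end{question}

\end{document}
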